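\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem*{bigtheo}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Pian}{\Pi^{H\text{-an}}}

\title{Overconvergent automorphic forms, stabilization and finite slope}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Coleman and Mazur asked whether an analytic family of finite slope overconvergent eigenforms on a punctured disc can converge to an eigenform of infinite slope. We show that the answer is no for every reductive group, every prime $p$ and every weight. This follows from an analogue, for analytic vectors and in families, of Bernstein's stabilization theorem. The proof is by analytic continuation on the group, and uses no Galois representations.
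\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Overconvergent eigenforms of finite slope vary in analytic families, and one would like to know how such a family can degenerate. Coleman and Mazur (\cite{CM}) asked whether a family parametrized by a punctured disc can converge, at the puncture, to an overconvergent eigenform of infinite slope. Buzzard and Calegari (\cite{BC}) recast the question as a valuative criterion of properness. For modular forms it was settled by Diao and Liu (\cite{DL}).

\begin{bigtheo}[Diao--Liu]
Every morphism from the punctured unit disc to the eigencurve extends to the disc.
\end{bigtheo}

Their proof uses the crystalline periods of families of Galois representations. The earlier cases, $p=2$ in tame level one (\cite{BC}) and integral weights (\cite{Ca}), rest on analytic continuation: a form of finite slope extends far into the supersingular locus, and a nonzero form killed by $U_p$ does not. Ye (\cite{Ye}) gave a second proof of the theorem along these lines, and pointed to the problem of treating higher-dimensional eigenvarieties. The analyticity of the family is essential, because a sequence of finite slope eigenforms can converge to one of infinite slope (\cite{CS}).

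For Hilbert modular forms, Hattori (\cite{Ha}) proved the criterion at certain integral weights, under restrictions on the primes above $p$. Zhu (\cite{Zh}) recently proved it under a condition on Sen weights, and unconditionally when there is one prime above $p$. These results all concern $\mathrm{GL}_2$. For a general group, Galois representations are not known to exist, and the explicit description of the correspondence $U_p$ used in \cite{BC} and \cite{Ha} is not available.

We follow Emerton (\cite{Em1}, \cite{Em2}) in viewing an overconvergent form as an analytic highest weight vector in a $p$-adic Banach representation $\Pi$ of a reductive group $G$. This covers automorphic forms on groups compact at infinity, and completed cohomology of any group in any degree. The Hecke operator $U$ is attached to an arbitrary parabolic subgroup $P=MN$ and to an element $t$ contracting $N$. We answer the question of Coleman and Mazur in this generality.

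\begin{bigtheo}[Theorem \ref{punctured}]
Let $G$ be the group of points of a connected reductive group over $\Q_p$, and $\Pi$ a Banach representation of $G$. Let $v(z)$ be an analytic family of finite slope overconvergent eigenforms in $\Pi$, parametrized by the punctured disc. If $v(z)$ has a nonzero limit as $z \to 0$, this limit is an overconvergent eigenform of finite slope.
\end{bigtheo}

There is no condition on $p$ or on the limiting weight. The group need not be quasi-split, and $\Pi$ need not be admissible or unitary. The theorem is deduced from a statement about the powers of $U$ in a family (Theorem \ref{main}). In a fixed weight, that statement extends Bernstein's stabilization theorem from smooth vectors to analytic vectors.

\begin{bigtheo}[Corollary \ref{stab}]
Fix a weight and a radius of analyticity. There is an integer $k$, independent of $\Pi$, such that $\ker U^{k+1} = \ker U^{k}$ on every $U$-stable space of overconvergent forms of this weight and radius.
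\end{bigtheo}

Here is the idea. The vector $U^k x$ is an average of translates $n t^k x$. Along the negative root subgroup of a simple root $\alpha$, each translate continues analytically, up to an explicit multivalued factor, to the complement of a small disc in $\mathbb{P}^1$. The position of this disc depends on $n$. Unless the weight is a nonnegative integer at $\alpha$, singularities in different discs cannot cancel, so a relation $U^k x=0$ forces partial sums to vanish. By translating the root subgroup, we detect in this way all the coordinates of $n$ outside a Levi subgroup. Along that Levi subgroup we reduce to locally algebraic vectors, where Bernstein's theorem applies. The principle that the kernel of $U_p$ is controlled by analytic continuation comes from \cite{BC}. The division into a locally algebraic Levi part and a part where translates of a highest weight vector can be separated also underlies the irreducibility theorem of Orlik and Strauch (\cite{OS}).

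The valuative criterion concerns systems of eigenvalues, and does not presuppose a convergent family of forms. For modular forms, $q$-expansions provide such a family. We do not know how to produce one for a general group, and so we do not prove the valuative criterion in full. We prove it for every punctured disc that carries a meromorphic family of eigenforms (Corollary \ref{emerton}). For groups compact at infinity, a separate counting argument gives it for all punctured discs, provided the limiting weight avoids a set of measure zero (Theorem \ref{almost}).

The text is arranged as follows. Section \ref{forms} defines the spaces of forms. The analytic continuation is carried out in Section \ref{continuation}, and is used in Section \ref{decomposition} to break up the Hecke operator. Section \ref{stabilization} proves the stabilization theorem. Sections \ref{families} and \ref{eigenvarieties} treat families and eigenvarieties. The appendix recalls Bernstein's theorem and proves the lemma in one variable on which Section \ref{decomposition} depends.

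\section{Banach representations and overconvergent forms} \label{forms}

\subsection{Group data}

Let $\mathbf{G}$ be a connected reductive group over $\Q_p$ and $\mathbf{P}=\mathbf{M}\mathbf{N}$ a parabolic subgroup with a Levi decomposition. Groups over finite extensions of $\Q_p$ are included by restriction of scalars. We write $G,M,N,\dots$ for the groups of $\Q_p$-points. Let $t \in M$ be the value at $p$ of a $\Q_p$-rational central cocharacter of $\mathbf{M}$ whose weights on $\operatorname{Lie} \mathbf{N}$ are positive. Let $N_0 \subset N$ be a compact open subgroup with $tN_0t^{-1} \subset N_0$. The groups $N_j = t^j N_0 t^{-j}$ form a basis of neighbourhoods of $1$ in $N$.

Let $E$ be a finite extension of $\Q_p$ splitting $\mathbf{G}$. All our statements can be checked after enlarging $E$. Choose a split maximal torus $\mathbb{T} \subset \mathbf{M}_E$ and a Borel subgroup $\mathbb{T}\mathbb{N}^+ \subset \mathbf{P}_E$ of $\mathbf{G}_E$. Then $\mathbf{N}_E \subset \mathbb{N}^+$. Let $\mathbb{N}^-$ be the opposite unipotent group, and write $\mathfrak{g} = \mathfrak{n}^- \oplus \mathfrak{t} \oplus \mathfrak{n}^+$ for the Lie algebra of $\mathbf{G}_E$, with enveloping algebra $\cU(\mathfrak{g})$.

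Let $\Delta$ be the set of simple roots and $\Delta_M \subset \Delta$ that of $\mathbf{M}_E$. We have $\alpha(t)=1$ for $\alpha \in \Delta_M$, and $|\alpha(t)|<1$ for the other simple roots. For $\alpha \in \Delta$, fix a homomorphism $\mathrm{SL}_2 \to \mathbf{G}_E$ attached to $\alpha$. It gives root subgroups $x_\alpha : \mathbb{G}_a \to \mathbb{N}^+$ and $y_\alpha : \mathbb{G}_a \to \mathbb{N}^-$, and the coroot $\alpha^\vee$. Put $Y_\alpha = dy_\alpha(1)$.

If $R$ is an $E$-algebra and $\kappa \in \mathfrak{t}^* \otimes_E R$, put $\kappa_\alpha = \kappa(d\alpha^\vee(1)) \in R$. We call $\kappa$ a \emph{weight} if $\kappa_\beta$ is a nonnegative integer for all $\beta \in \Delta_M$. This condition is empty when $\mathbf{P}$ is a Borel subgroup.

\subsection{Overconvergent forms}

A Banach representation of $G$ is an $E$-Banach space $\Pi$ with a continuous linear action of $G$. Its locally analytic vectors form a $\mathfrak{g}$-module $\Pi^{\mathrm{la}}$. Fix an open subgroup $H=\exp(\mathfrak{h})$ of $G$, where $\mathfrak{h}$ is a small $\Z_p$-lattice in $\operatorname{Lie} G$ with $[\mathfrak{h},\mathfrak{h}] \subset p^2 \mathfrak{h}$. A vector $v$ is \emph{$H$-analytic} if $X \mapsto \exp(X)v$ is given, in coordinates on $\mathfrak{h}$, by a power series converging on the closed unit polydisc. This series is then $\sum_i X^i v/i!$. The $H$-analytic vectors form a Banach space $\Pian$, on which $\mathfrak{g}$ acts continuously.

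\begin{defi} \label{defform}
Let $\kappa \in \mathfrak{t}^*$ be a weight. An \emph{overconvergent form} of weight $\kappa$ and radius $H$ is an $N_0$-invariant vector $x \in \Pian$ such that
\begin{equation} \label{hw}
\mathfrak{n}^+ x=0, \qquad Xx = \kappa(X)x \quad (X \in \mathfrak{t}), \qquad Y_\beta^{\kappa_\beta+1}x=0 \quad (\beta \in \Delta_M).
\end{equation}
\end{defi}

The last condition says that $x$ generates a finite-dimensional representation of $\operatorname{Lie}\mathbf{M}$. We retain only the derivative of the usual weight character, so the nebentypus is arbitrary.

\begin{rema}
Suppose that $\mathbf{G}$ comes from a group over $\Q$ which is compact at infinity, and take for $\Pi$ the space of continuous functions on $\mathbf{G}(\Q)\backslash \mathbf{G}(\mathbb{A}_f)/K^p$. We then recover the overconvergent automorphic forms of \cite{Ch} and \cite{Lo}; see \cite[\S 3.10]{Lo} for the comparison. For an arbitrary group over $\Q$, one takes for $\Pi$ a completed cohomology group, as in \cite{Em1} and \cite{HL}.
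\end{rema}

To study families we work with polar parts in a variable $z$. For an $E$-vector space $V$, put
$$\cP(V) = V \otimes_E \big( E(\!(z)\!)/E[[z]] \big).$$
Its elements are finite sums $\sum_{i \geq 1} v_i z^{-i}$. Linear operators on $V$ act coefficientwise. If $V$ is a module over an $E$-algebra $A$, then $\cP(V)$ is a module over $A[[z]]$.

\begin{defi}
For a weight $\kappa \in \mathfrak{t}^*[[z]]$, let $\cS_\kappa(\Pi)$ be the $E[[z]]$-module of $N_0$-invariant elements $x \in \cP(\Pian)$ satisfying \eqref{hw}.
\end{defi}

\subsection{Hecke operators}

For a compact open subgroup $N' \subset N$, let $e_{N'}$ denote the average over $N'$. It is defined on vectors whose stabilizer in $N$ is open. The Hecke operator on $N_0$-invariant vectors is
$$Ux = e_{N_0} t x = \frac{1}{[N_0:N_1]} \sum_{n \in N_0/N_1} n t x .$$
Other usual normalizations differ from this one by an invertible factor. For $0 \leq j \leq k$ we have
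\begin{equation} \label{hecke}
t^j U^{k-j} x = e_{N_j} t^k x .
\end{equation}
An \emph{eigenform} is a nonzero form $x$ with $Ux=\lambda x$ for a scalar $\lambda$. It has \emph{finite slope} if $\lambda \neq 0$, and \emph{infinite slope} otherwise.

\section{Analytic continuation} \label{continuation}

In this section and the next, we fix a weight $\kappa \in \mathfrak{t}^*[[z]]$.

\subsection{Continuation of the translates}

Choose a split reductive model $\mathcal{G}$ of $(\mathbf{G}_E,\mathbb{T})$ over $\cO_E$. After conjugating it by a power of $t$, we may assume that $N_0 \subset \mathcal{G}(\cO_E)$. For $r \geq 1$, let $\mathbb{G}_r$ be the affinoid group of points of $\mathcal{G}$ congruent to $1$ modulo $p^r$. It is a polydisc, it is normalized by $N_0$, and multiplication gives an isomorphism
$$\mathbb{N}_r^- \times \mathbb{T}_r \times \mathbb{N}_r^+ \simeq \mathbb{G}_r .$$
We fix $r$ large enough for the following two conditions to hold:
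\begin{itemize}
\item the logarithm maps $\mathbb{N}_r^-$ into the closed unit polydisc defined by $\mathfrak{h}$;
\item the formula $\tau^\kappa = \exp (\kappa(\log \tau))$ defines an element of $\cO(\mathbb{T}_r)[[z]]$.
\end{itemize}
The second condition involves only $\kappa(0)$. We let $\cU(\mathfrak{g})$ act by left-invariant differential operators on the space $\cO(\mathbb{G}_r,\Pi)$ of $\Pi$-valued rigid analytic functions.

For $g \in \mathbb{G}_r(E)$ and $n \in N_0$, the element $n^{-1}g = (n^{-1}gn)n^{-1}$ lies in the big cell. We can therefore write uniquely
\begin{equation} \label{cell}
n^{-1} g = \bar{n}\, \tau\, n^+, \qquad \bar{n} \in \mathbb{N}_r^-(E), \quad \tau \in \mathbb{T}_r(E), \quad n^+ \in \mathbb{N}^+(\cO_E).
\end{equation}

\begin{defi}
For $\alpha \in \Delta$, let $\mathbb{N}^\alpha$ be the product of the positive root groups other than that of $\alpha$. We define $a_{\alpha,g}(n) \in \cO_E$ by $n^+ \in x_\alpha(a_{\alpha,g}(n))\, \mathbb{N}^\alpha(E)$.
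\end{defi}

This is a continuous function of $(g,n)$.

\begin{prop} \label{cont}
Let $x \in \cS_\kappa(\Pi)$, $k \geq 0$ and $n \in N_0$. There is a unique $F_n \in \cP(\cO(\mathbb{G}_r,\Pi))$ such that
$$(uF_n)(1) = u \, n t^k x \qquad \text{for all } u \in \cU(\mathfrak{g}).$$
Let $\alpha \in \Delta$, $g \in \mathbb{G}_r(E)$ and $a = a_{\alpha,g}(n)$. Then, as power series in $s$,
$$F_n(g\, y_\alpha(s)) = (1+as)^{\kappa_\alpha}\, \varphi\Big(\frac{s}{1+as}\Big),$$
where $\varphi$ is a polar part whose coefficients are $\Pi$-valued analytic functions on the closed disc of radius $|p|^r |\alpha(t)|^{-k}$.
\end{prop}

\begin{proof}
Uniqueness holds because an analytic function on a polydisc is determined by its Taylor series. The formula
$$\Phi(\exp X) = \sum_i \frac{X^i t^k x}{i!} = t^k \sum_i \frac{(\operatorname{Ad}(t^{-k})X)^i x}{i!}$$
defines an analytic function on the group $t^k \mathbb{N}_r^- t^{-k}$. This group contains $\mathbb{N}_r^-$, and contains $y_\alpha(s')$ for $|s'| \leq |p|^r|\alpha(t)|^{-k}$. Define $F$ on $\mathbb{G}_r = \mathbb{N}_r^-\mathbb{T}_r\mathbb{N}_r^+$ by
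$$F(\bar{n}\tau n^+) = \tau^\kappa\, \Phi(\bar{n}).$$
The identity $(uF)(1) = u t^k x$ holds for $u \in \cU(\mathfrak{n}^-)$ by construction. Both $F$ and $t^k x$ are killed by $\mathfrak{n}^+$ and have weight $\kappa$, so it holds for all $u$. The function $F_n(g) = n \cdot F(n^{-1}gn)$ then has the required Taylor series.

In $\mathrm{SL}_2$ we have the identity
$$x_\alpha(a)\, y_\alpha(s) = y_\alpha\Big(\frac{s}{1+as}\Big)\, \alpha^\vee(1+as)\, x_\alpha\Big(\frac{a}{1+as}\Big).$$
Moreover $y_\alpha(s)$ normalizes $\mathbb{N}^\alpha$. With the notation of \eqref{cell}, it follows that for small $s$
$$n^{-1} g\, y_\alpha(s)\, n \ \in\ \bar{n}\, y_\alpha\Big(\alpha(\tau)^{-1}\frac{s}{1+as}\Big) \cdot \tau\, \alpha^\vee(1+as) \cdot \mathbb{N}^+ .$$
This gives the formula, with $\varphi(s') = \tau^\kappa\, n\cdot \Phi(\bar{n}\, y_\alpha(\alpha(\tau)^{-1}s'))$. Since $|\alpha(\tau)|=1$, the function $\varphi$ converges on the stated disc.
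\end{proof}

\begin{rema}
The function $F_n$ agrees with the orbit map of $nt^kx$ near $1$, but in general only on a neighbourhood that shrinks as $k$ grows. What we use is its continuation to the fixed polydisc $\mathbb{G}_r$.
\end{rema}

\subsection{Position of the singularities}

For $g=1$, the number $a_{\alpha,g}(n)$ sees only the coordinate of $n$ along the simple root $\alpha$. Varying $g$ reveals the coordinates along non-simple roots. For $J \subset \Delta$, let $\mathbb{L}_J$ be the standard Levi subgroup of $\mathbf{G}_E$ with simple roots $\Delta \setminus J$.

\begin{prop} \label{position}
There are finitely many pairs $(\alpha_i,g_i) \in J \times \mathbb{G}_r(E)$ with the following property. If $n,n' \in N_0$ satisfy $a_{\alpha_i,g_i}(n) = a_{\alpha_i,g_i}(n')$ for all $i$, then $n^{-1}n' \in \mathbb{L}_J(E)$.
\end{prop}

\begin{proof}
Since $\mathbb{L}_J$ is the intersection of the $\mathbb{L}_{\{\alpha\}}$ for $\alpha \in J$, we may assume that $J=\{\alpha\}$. Let $V$ be an irreducible representation of $\mathbf{G}_E$ whose highest weight pairs to some $q>0$ with $\alpha^\vee$ and to $0$ with the other simple coroots. Let $v^+$ be a highest weight vector. Let $\ell$ be the linear form with $\ell(v^+)=1$ that vanishes on the other weight spaces. For $n \in \mathbb{N}^+$, put $\psi_n(g) = \ell(n^{-1}gv^+)$.

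In \eqref{cell} we have $\ell(n^+ Y_\alpha v^+) = q\, a_{\alpha,g}(n)$. Hence $\psi_n(g) \neq 0$ and
$$q\, a_{\alpha,g}(n) = (Y_\alpha \psi_n)(g)/\psi_n(g).$$
The equality $a_{\alpha,g}(n)=a_{\alpha,g}(n')$ is thus equivalent to
\begin{equation} \label{wr}
\big(\psi_{n'} \cdot Y_\alpha\psi_n - \psi_n \cdot Y_\alpha \psi_{n'}\big)(g)=0 .
\end{equation}
For fixed $g$, this is a polynomial equation in $(n,n') \in \mathbb{N}^+ \times \mathbb{N}^+$. By noetherianity, finitely many $g \in \mathbb{G}_r(E)$ impose all these equations.

Suppose then that \eqref{wr} holds for all $g \in \mathbb{G}_r(E)$. By Zariski density, the rational function $\psi_n/\psi_{n'}$ on $\mathbf{G}_E$ is killed by $Y_\alpha$. It is also right invariant under the stabilizer of the line $Ev^+$, which is the standard parabolic subgroup with Levi $\mathbb{L}_{\{\alpha\}}$. The Lie algebra of this subgroup and $Y_\alpha$ together generate $\mathfrak{g}$, so $\psi_n/\psi_{n'}$ is constant. The translates of $v^+$ span $V$, so $n^{-1}n'$ stabilizes the line $E\ell$. The stabilizer of that line is the opposite parabolic subgroup, whose intersection with $\mathbb{N}^+$ lies in $\mathbb{L}_{\{\alpha\}}$.
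\end{proof}

\section{Decomposition of the Hecke operator} \label{decomposition}

\subsection{The Levi subgroup attached to a weight}

Let $J$ be the set of $\alpha \in \Delta$ such that the power series $\kappa_\alpha$ is not a constant in $\Z_{\geq 0}$. It is disjoint from $\Delta_M$. Over $\overline{\Q}_p$, each Galois conjugate of $\mathbb{L}_J$ is the Levi subgroup containing $\mathbf{M}$ of a parabolic subgroup containing $\mathbf{P}$, so it is again standard. The intersection of these conjugates is therefore a standard Levi subgroup $\mathbf{L} \supset \mathbf{M}$, defined over $\Q_p$. Its set $\Delta_L$ of simple roots is disjoint from $J$.

Let $\mathbf{Q} = \mathbf{L}\mathbf{N}_Q$ be the corresponding parabolic subgroup containing $\mathbf{P}$, and put $N_L = N \cap L$. Then $N = N_Q \rtimes N_L$. A $\Q_p$-point lying in $\mathbb{L}_J$ lies in all its conjugates, so
\begin{equation} \label{rational}
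N \cap \mathbb{L}_J(E) = N_L .
\end{equation}

\subsection{Vanishing of partial sums}

For $\alpha \in J$, let $d_\alpha$ be the order of $\kappa_\alpha - \kappa_\alpha(0)$ at $z=0$ if $\kappa_\alpha(0) \in \Z_{\geq 0}$, and let $d_\alpha=0$ otherwise. It is finite, and is zero when $\kappa$ is constant.

\begin{lemm} \label{onestep}
Let $\alpha \in J$, $g \in \mathbb{G}_r(E)$ and $\varepsilon \in p^{\Z}$. Let $k$ be such that $|\alpha(t)|^k \leq \varepsilon |p|^r$. Let $x \in \cS_\kappa(\Pi)$, and let $S \subset N_0$ be a finite set with $\sum_{n \in S} n t^k x=0$. Then, for every closed disc $B \subset E$ of radius $\varepsilon$,
$$z^{d_\alpha} \sum_{n \in S,\ a_{\alpha,g}(n) \in B} n t^k x = 0.$$
\end{lemm}

\begin{proof}
Let $F_n$ be as in Proposition \ref{cont}. The Taylor series of $\sum_{n \in S} F_n$ vanishes, so this sum is zero on $\mathbb{G}_r$. Let $g' \in \mathbb{G}_r(E)$, evaluate the sum at $g'y_\alpha(s)$, and apply a continuous linear form on $\Pi$. By Proposition \ref{cont}, the resulting relation satisfies the hypotheses of Lemma \ref{separation} with $\mu=\kappa_\alpha$. We apply that lemma and set $s=0$. Since $E$ is discretely valued, continuous linear forms separate the points of $\Pi$, and we obtain
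$$z^{d_\alpha} \sum_{n \in S,\ a_{\alpha,g'}(n) \in B} F_n(g') = 0 .$$
The disc $B$ is open and closed in $E$. So for $g'$ close to $g$, the set of summation is the fixed set $S' = \{ n \in S : a_{\alpha,g}(n) \in B\}$. The analytic function $z^{d_\alpha}\sum_{n \in S'} F_n$ thus vanishes on a nonempty open subset of $\mathbb{G}_r(E)$, hence identically. Its value at $1$ is the sum in the statement.
\end{proof}

\begin{prop} \label{partial}
There is an integer $c_0 \geq 0$, equal to $0$ if $\kappa$ is constant, with the following property. Let $N' \subset N$ be a compact open subgroup containing $N_0 \cap N_L$. Then for all sufficiently large $k$, all $\Pi$ and all $x \in \cS_\kappa(\Pi)$,
$$e_{N_0} t^k x=0 \quad \Longrightarrow \quad z^{c_0} e_{N'} t^k x=0 .$$
\end{prop}

\begin{proof}
Take pairs $(\alpha_i,g_i)_{1 \leq i \leq m}$ as in Proposition \ref{position}, and put $c_0 = \sum_i d_{\alpha_i}$. These choices do not depend on $N'$. Let $a = (a_{\alpha_i,g_i})_i : N_0 \to E^m$.

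Since $e_{N'} = e_{N'}e_{N' \cap N_0}$, we may assume that $N' \subset N_0$. By Proposition \ref{position} and \eqref{rational}, the compact sets $a(N')$ and $a(N_0 \setminus N')$ are disjoint. Choose $\varepsilon \in p^{\Z}$ such that no closed polydisc of radius $\varepsilon$ meets both. Take $k$ so large that $N_k \subset N'$ and $|\alpha(t)|^k \leq \varepsilon|p|^r$ for all $\alpha \in J$.

Let $S$ be a set of representatives of $N_0/N_k$. By hypothesis $\sum_{n \in S} nt^kx=0$. Applying Lemma \ref{onestep} once for each $i$, we find that
$$z^{c_0} \sum_{n \in S,\ a(n) \in B} n t^k x=0$$
for every closed polydisc $B \subset E^m$ of radius $\varepsilon$. We add these relations over the distinct polydiscs that meet $a(N')$. The result is a sum over $S \cap N'$, which is a set of representatives of $N'/N_k$.
\end{proof}

\section{Stabilization} \label{stabilization}

\begin{theo} \label{main}
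Let $\kappa \in \mathfrak{t}^*[[z]]$ be a weight. There is an integer $c \geq 0$, equal to $0$ if $\kappa$ is constant, with the following property. For every $j \geq 0$ there is $k \geq j$ such that, for every Banach representation $\Pi$ and every $x$ with $x, Ux, \dots, U^kx \in \cS_\kappa(\Pi)$,
$$U^k x=0 \quad \Longrightarrow \quad z^c\, U^{k-j}x=0 .$$
\end{theo}

The essential point is that $c$ does not depend on $j$. If the assertion holds for $k$, it holds for any $k' \geq k$, as one sees by applying it to $U^{k'-k}x$.

\begin{coro} \label{stab}
Let $\kappa \in \mathfrak{t}^*$ be a weight. There is an integer $k$, independent of $\Pi$, such that $\ker U^{k+1} = \ker U^k$ on every $U$-stable space of overconvergent forms of weight $\kappa$ and radius $H$.
\end{coro}

\begin{proof}
For $v$ in such a space, apply the theorem to $x=z^{-1}v$, with $j=1$ and $c=0$.
\end{proof}

We now prove the theorem. Proposition \ref{partial} lets us shrink $N_0$ in the directions of $N_Q$, and it remains to treat those of $N_L$.

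\subsection{Locally algebraic directions}

We say that $x \in \cS_\kappa(\Pi)$ is \emph{$L$-integrable} if $Y_\beta^{\kappa_\beta+1}x=0$ for all $\beta \in \Delta_L$.

\begin{prop} \label{smooth}
Let $j \geq 0$. There are a compact open subgroup $N' \subset N$ containing $N_0 \cap N_L$, and an integer $k \geq j$ with $N_k \subset N'$, such that for all $\Pi$ and all $L$-integrable $x \in \cS_\kappa(\Pi)$,
$$e_{N'}t^kx=0 \quad \Longrightarrow \quad e_{N_j}t^kx=0 .$$
\end{prop}

\begin{proof}
We first attach a smooth vector to $x$. Let $\iota : \mathbf{L}' \to \mathbf{L}$ be the simply connected cover of the derived group, and put $\mathfrak{l}' = \operatorname{Lie}\mathbf{L}'_E$. We identify $N_L$ with the unipotent radical of the parabolic subgroup $P' = \iota^{-1}(P)$ of $L'$. Let $V$ be the irreducible representation of $\mathbf{L}'_E$ with highest weight $(\kappa_\beta)_{\beta \in \Delta_L}$ and highest weight vector $v^+$. Let $\Pi_Q \subset \Pi^{\mathrm{la}}$ be the subspace killed by $\operatorname{Lie} N_Q$. On $\Pi_Q$ the group $N_Q$ acts smoothly and commutes with $\mathfrak{l}'$. Put
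$$\mathcal{V} = \operatorname{Hom}_{\mathfrak{l}'}(V, \cP(\Pi_Q)).$$
The group $N_Q$ and the centre of $L$ act on $\mathcal{V}$ by composition, and $\gamma \in L'$ acts by $\phi \mapsto \iota(\gamma) \circ \phi \circ \gamma^{-1}$. The map $\operatorname{ev} : \phi \mapsto \phi(v^+)$ is injective, and commutes with $N = N_Q \rtimes N_L$.

If $x$ is $L$-integrable, the presentation of $V$ by generators and relations gives a unique $\phi \in \mathcal{V}$ with $\operatorname{ev}(\phi)=x$. Its values have $H$-analytic coefficients. Hence its orbit map under $L'$ is given by a convergent power series on a neighbourhood of $1$ depending only on $H$ and $V$. This series is constant, because $\mathfrak{l}'$ kills $\phi$. So $\phi$ is fixed by a compact open subgroup $K \subset L'$ independent of $x$ and $\Pi$. We choose $K$ as in Theorem \ref{bernstein}.

Decomposing a multiple of the cocharacter that defines $t$, we write $t^f = t_0\, \iota(b)$ with $f \geq 1$, $t_0$ central in $L$, and $b$ in the split centre of the Levi subgroup of $P'$. After increasing $f$, the element $b$ is strictly positive for $(P',K)$. Put $T = e_K b e_K$ and $N^{(l)} = b^l (K \cap N_L) b^{-l}$ for $l \in \Z$. By the Iwahori decomposition of $K$, we have
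\begin{equation} \label{levels}
e_{N^{(l)}} b^i \phi = b^l\, T^{i-l} \phi \qquad (i \geq l).
\end{equation}

Choose $l_0 \leq l_1$ with $N^{(l_0)} \supset N_0 \cap N_L$ and $N^{(l_1)} \subset N_j$. By Corollary \ref{identity}, there is $h \in \Q[L']$ such that $T^{i-l_1}\phi = h\, T^{i-l_0}\phi$ for all large $i$. Neither $h$ nor the lower bound on $i$ depends on $\phi$. Put $h' = b^{l_1} h b^{-l_0}$ and $\xi = t_0^i b^i \phi$. Since $t_0$ commutes with $L'$, equation \eqref{levels} gives
$$e_{N^{(l_1)}} \xi = h'\, e_{N^{(l_0)}} \xi .$$

Let $C_1 = N_j \cap N_Q$. Choose a compact open subgroup $C_0 \subset N_Q$, normalized by $N^{(l_0)}$, such that $\iota(\gamma) C_0\, \iota(\gamma)^{-1} \subset C_1$ for the finitely many $\gamma$ in the support of $h'$. Then $e_{C_1}h' = e_{C_1}h'e_{C_0}$. With $N' = C_0 N^{(l_0)}$, we obtain
\begin{equation} \label{shrink}
e_{C_1} e_{N^{(l_1)}} \xi = e_{C_1} h'\, e_{N'} \xi .
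\end{equation}

Finally take $k = fi$, with $i$ large enough for the above and for $k \geq j$ and $N_k \subset N'$. The vector $\operatorname{ev}(\xi)$ is a multiple of $t^kx$ by an element of $E^\times$. If $e_{N'}t^kx=0$, then $e_{N'}\xi=0$ by injectivity of $\operatorname{ev}$. By \eqref{shrink}, $e_{C_1}e_{N^{(l_1)}}t^kx=0$. Both $C_1$ and $N^{(l_1)}$ lie in $N_j$, so $e_{N_j}t^kx=0$.
\end{proof}

\subsection{Theta operators}

Let $I$ be the set of $\alpha \in \Delta \setminus \Delta_M$ such that $\kappa_\alpha$ is a constant in $\Z_{\geq 0}$. We have $\Delta_L \subset \Delta_M \cup I$. For $\alpha \in I$, put
$$\theta_\alpha = Y_\alpha^{\kappa_\alpha+1}, \qquad s_\alpha \cdot \kappa = \kappa - (\kappa_\alpha+1)\alpha .$$

\begin{lemm} \label{theta}
The element $s_\alpha \cdot \kappa$ is a weight, $\theta_\alpha$ maps $\cS_\kappa(\Pi)$ to $\cS_{s_\alpha \cdot \kappa}(\Pi)$, and for $x \in \cS_\kappa(\Pi)$
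$$U \theta_\alpha x = \alpha(t)^{-\kappa_\alpha-1}\, \theta_\alpha U x.$$
\end{lemm}

\begin{proof}
The first assertion holds because $\langle \alpha, \beta^\vee \rangle \leq 0$ for $\beta \in \Delta_M$. Let $\mathfrak{a}$ be the left ideal of $\cU(\mathfrak{g}) \otimes E[[z]]$ that defines the Verma module of highest weight $\kappa$. The class of $\theta_\alpha$ in this module has weight $s_\alpha \cdot \kappa$ and is killed by $\mathfrak{n}^+$. It is therefore fixed by the algebraic action of $\mathbb{N}^+$, which means that $\operatorname{Ad}(n)\theta_\alpha - \theta_\alpha \in \mathfrak{a}$ for $n \in N$.

The space of vectors killed by $\mathfrak{a}$ is stable under $N$ and $t$, and we have just seen that $\theta_\alpha$ commutes with $N$ on it. Together with $\operatorname{Ad}(t)\theta_\alpha = \alpha(t)^{-\kappa_\alpha-1}\theta_\alpha$, this gives the $N_0$-invariance of $\theta_\alpha x$ and the formula for $U$.

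For $\beta \in \Delta_M$, a power of $Y_\beta$ kills $\theta_\alpha x$, since a power of it kills $x$ and $\operatorname{ad} Y_\beta$ is locally nilpotent. The last condition of \eqref{hw} for $\theta_\alpha x$ then follows from the representation theory of $\mathfrak{sl}_2$.
\end{proof}

\subsection{End of the proof}

The orbit of $\kappa$ under the dot action of the Weyl group is finite. We argue by induction on the number of its elements that lie in $\kappa - \sum_{\alpha \in \Delta} \Z_{\geq 0}\, \alpha$. For $\alpha \in I$, this number is smaller for $s_\alpha \cdot \kappa$ than for $\kappa$. We may thus assume that the theorem holds for $s_\alpha \cdot \kappa$, with a constant $c_\alpha$. Let $c$ be the maximum of the $c_\alpha$ and of the constant $c_0$ of Proposition \ref{partial}. It is zero if $\kappa$ is constant.

Fix $j$. Let $N'$ and $k_1 \geq j$ be the subgroup and the integer given by Proposition \ref{smooth}. Choose $k \geq k_1$ so large that Proposition \ref{partial} holds for $N'$, and that the theorem holds for each $s_\alpha \cdot \kappa$ with $k_1$ in place of $j$. Let $x$ be as in the theorem, with $U^kx=0$, and put
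$$x' = z^c\, U^{k-k_1}x \in \cS_\kappa(\Pi).$$

For $\alpha \in I$, Lemma \ref{theta} shows that $U^i\theta_\alpha x \in \cS_{s_\alpha \cdot \kappa}(\Pi)$ for $0 \leq i \leq k$, and that $U^k\theta_\alpha x=0$. By induction $z^c U^{k-k_1}\theta_\alpha x=0$, that is, $\theta_\alpha x'=0$. Hence $x'$ is $L$-integrable.

Since $N_{k_1} \subset N'$, formula \eqref{hecke} and Proposition \ref{partial} give
$$e_{N'}t^{k_1}x' = z^c e_{N'}t^kx=0.$$
By Proposition \ref{smooth}, $e_{N_j}t^{k_1}x'=0$. By \eqref{hecke} again, this vector is $z^c t^j U^{k-j}x$. This proves Theorem \ref{main}.

\section{The case of analytic families} \label{families}

\subsection{Formal families}

\begin{theo} \label{formal}
Let $\kappa \in \mathfrak{t}^*[[z]]$ be a weight, and let $v \in \Pian[[z]]$ be a nonzero $N_0$-invariant element satisfying \eqref{hw}. Suppose that $Uv = \lambda v$ with $\lambda \in E[[z]]$. Then $\lambda$ is either zero or a unit.
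\end{theo}

\begin{proof}
Dividing by a power of $z$, we may assume that $v(0) \neq 0$. Suppose that $\lambda$ has finite order $\nu \geq 1$. Let $c$ be the constant of Theorem \ref{main}, choose $j>c$, and let $k$ be the corresponding integer. Let $x$ be the polar part of $z^{-k\nu}v$. Then $U^ix = \lambda^i x$ belongs to $\cS_\kappa(\Pi)$ for all $i$, and $U^kx=0$. By the theorem, $z^{c-k\nu}\lambda^{k-j}v$ has no pole. But its order at $z=0$ is $c-j\nu<0$, a contradiction.
\end{proof}

\subsection{The question of Coleman and Mazur}

Let $D$ be the closed unit disc over $E$, and $D^* = D \setminus \{0\}$. An \emph{analytic family of eigenforms} on $D^*$ is a Laurent series $v = \sum_{i \in \Z} v_i z^i$, converging in $\Pian$ for $0<|z|\leq 1$, which is $N_0$-invariant, satisfies \eqref{hw} for a weight $\kappa \in \mathfrak{t}^* \otimes \cO(D^*)$, and satisfies $Uv=\lambda v$ for some $\lambda \in \cO(D^*)$. It has \emph{finite slope} if $\lambda$ has no zero on $D^*$.

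\begin{theo} \label{punctured}
Let $v$ be an analytic family of finite slope eigenforms on $D^*$. Suppose that $v(z)$ has a nonzero limit in $\Pi \widehat{\otimes}_E \mathbb{C}_p$ as $z \to 0$. Then $v$, $\kappa$ and $\lambda$ extend analytically to $D$, and $\lambda(0) \neq 0$. In particular the limit is an overconvergent eigenform of finite slope.
\end{theo}

\begin{proof}
The family is bounded in $\Pi$ near $0$. By the Cauchy inequalities, $v_i=0$ for $i<0$, and the limit is $v_0$. Choose a continuous linear form $\ell$ on $\Pi$ with $\ell(v_0)=1$. We have
$$\lambda\, \ell(v) = \ell(Uv), \qquad \kappa(X)\,\ell(v) = \ell(Xv) \quad (X \in \mathfrak{t}).$$
Hence $\lambda$ and $\kappa$ are bounded near $0$, and extend to $D$. Theorem \ref{formal}, applied to the Taylor expansions at $0$, shows that $\lambda(0) \neq 0$.
\end{proof}

Over an affinoid $\operatorname{Sp} A$, a family of eigenforms is defined in the same way, with $v \in \Pian \widehat{\otimes}_E A$, $\kappa \in \mathfrak{t}^* \otimes A$ and $\lambda \in A$.

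\begin{coro}
Let $v$ be a nowhere vanishing family of eigenforms over a connected affinoid. If it has finite slope at one point, it has finite slope at every point.
\end{coro}

\begin{proof}
Suppose not. By connectedness, there is a point at which $\lambda$ vanishes and is not nilpotent in the completed local ring $R$. Choose a prime ideal of $R$ maximal among those not containing $\lambda$. The quotient is a complete local domain of dimension one, whose normalization is $E'[[z]]$ for a finite extension $E'$ of $E$. The image of $\lambda$ in $E'[[z]]$ is neither zero nor a unit, and the image of $v$ is nonzero. This contradicts Theorem \ref{formal}.
\end{proof}

\section{The case of eigenvarieties} \label{eigenvarieties}

In this section $\mathbf{P}$ is a Borel subgroup, so that $\mathbf{M}$ is a torus. We shall use the following standard fact twice.

\begin{lemm} \label{finite}
Let $\mathcal{E} \to \mathcal{Z}$ be a finite morphism of rigid spaces. A morphism $D^* \to \mathcal{E}$ extends to $D$ as soon as its composite with $\mathcal{E} \to \mathcal{Z}$ does.
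\end{lemm}

\begin{proof}
We have $\mathcal{E} \times_{\mathcal{Z}} D = \operatorname{Sp} A$, with $A$ finite over $\cO(D)$. The image of $A$ in $\cO(D^*)$ consists of functions integral over $\cO(D)$. These are bounded, so they lie in $\cO(D)$.
\end{proof}

\subsection{Meromorphic families}

Let $M^+$ be the monoid of $m \in M$ with $mN_0m^{-1} \subset N_0$. It generates $M$ as a group, and acts on $N_0$-invariant vectors by $U_m = e_{N_0}m$. Let $\widehat{M}$ be the rigid space of continuous characters of $M$. The eigenvarieties of \cite{Em1} are by construction finite over $\widehat{M}$.

\begin{coro} \label{emerton}
Let $\mathcal{E}$ be a rigid space finite over $\widehat{M}$. Let $D^* \to \mathcal{E}$ be a morphism, and $\delta : M \to \cO(D^*)^\times$ the associated character. Suppose that there is a nonzero analytic family of eigenforms $v$ on $D^*$, with at most a pole at $0$, such that $U_m v= \delta(m)v$ for all $m \in M^+$. Then the morphism extends to $D$.
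\end{coro}

\begin{proof}
After multiplying by a power of $z$, the family has a nonzero limit at $0$. As in the proof of Theorem \ref{punctured}, $\delta(m) \in \cO(D)$ for $m \in M^+$, and by that theorem $\delta(t) \in \cO(D)^\times$. For $m \in M^+$ and $i$ large we have $t^im^{-1} \in M^+$, so $\delta(m)$ divides $\delta(t)^i$. Thus $\delta$ takes values in $\cO(D)^\times$. It is continuous, because the norm of $\cO(D)$ is attained on the circle $|z|=1$. It therefore defines a morphism $D \to \widehat{M}$, and Lemma \ref{finite} applies.
\end{proof}

\subsection{Almost all weights}

Suppose now that $\mathbf{G}$ comes from a group over $\Q$ that is compact at infinity, with $d = \dim \mathbf{N} \geq 1$. Let $\mathcal{E} \to \mathcal{W}$ be its eigenvariety, constructed as in \cite{Bu}, \cite{Ch} and \cite{Lo}. We use only the following features of the construction.
\begin{itemize}
\item After a finite extension of scalars, $\mathcal{W}$ is a finite union of open polydiscs.
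\item The space $\mathcal{E}$ is finite over the zero locus of the characteristic series $F(w,X) = 1+\sum_{n \geq 1} c_n(w)X^n$ of $U$. The coordinate $X$ is the inverse of the eigenvalue.
\item Over a closed polydisc $W' \subset \mathcal{W}$, the space of forms is a direct summand of a finite sum of Tate algebras in $d$ variables, and $U$ factors through restriction from polydiscs of larger radius.
\end{itemize}
By the last property, the matrix coefficients of $U$ on monomials of degree $i$ in the target have valuation bounded below by an increasing affine function of $i$. Serre's estimate (\cite[Proposition 7]{Se}) then gives a constant $A>0$ such that
\begin{equation} \label{growth}
-\log_p \|c_n\|_{W'} \ \geq\ A^{-1} n^{1+1/d} - A .
\end{equation}
We say that $\mathcal{E}$ is \emph{proper at} a weight $w_0$ if every morphism $D^* \to \mathcal{E}$, defined over any finite extension of $E$, whose weight extends to $D$ with value $w_0$ at $0$, extends to $D$.

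\begin{theo} \label{almost}
For every finite extension $E'$ of $E$, the eigenvariety is proper at all points of $\mathcal{W}(E')$ outside a set of Haar measure zero.
\end{theo}

\begin{proof}
It suffices to treat the $E'$-points of a closed polydisc $W$ contained in a larger one $W' \subset \mathcal{W}$. We normalize their radii to be $1$ and $R>1$. For an integer $h \geq 1$, put $m = \lceil \sqrt{h} \rceil$, and consider the closed polydiscs $B \subset W$ of radius $|p|^m$ centred at $E'$-points. Call $B$ \emph{bad} if, for some $n$, the function $c_n$ has a zero in $B(\mathbb{C}_p)$ and $\|c_n\|_B \geq p^{-nh}$.

We first count the bad polydiscs. By \eqref{growth}, such an $n$ is $O(h^d)$. The normalized reduction of $c_n$ on $B$ is a nonconstant polynomial, so it involves some variable $w_i$. Write $B = B_i \times B'$ accordingly, and view $c_n$ as a function of $w_i$ over the completed fraction field of $\cO(B')$. It has a zero in $B_i$. Its norm is at least $p^{-nh}$ on the disc of radius $1$, and at most $p^A$ on the disc of radius $R$. So it has at most $(nh+A)/\log_p R$ zeros in the unit disc. This bounds the number of possible $B_i$ for given $(n,i,B')$. The proportion of bad polydiscs is therefore $O(h^{2d+1}p^{-m})$, which tends to $0$.

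Suppose next that $B$ is not bad. For real $h' \leq h$, the quantity $\max_n |c_n(w)|\,p^{nh'}$ is independent of $w \in B$. Indeed, each term is either constant on $B$ or smaller than the term $n=0$, which is $1$. By the theory of Newton polygons, the slopes smaller than $h$ of the eigenvalues in weight $w$ lie in a discrete set independent of $w \in B$.

Finally, suppose that $\mathcal{E}$ is not proper at $w_0 \in W(E')$. Let $w(z)$ and $\lambda(z)$ be the weight and the eigenvalue along a punctured disc that does not extend. After shrinking the disc, $w$ takes values in $W$. By \eqref{growth}, $\lambda$ is bounded, so it extends to $D$. By Lemma \ref{finite}, it vanishes at $0$, to some order $\nu \geq 1$. Let $B$ be the polydisc containing $w_0$. If $m \leq v_p(z) \leq m+1$ and $h$ is large, then $w(z) \in B$ and
$$v_p(\lambda(z)) = \nu\, v_p(z) + \text{constant} < h .$$
These slopes do not form a discrete set. So $w_0$ lies in a bad polydisc for all large $h$. By the count above, the set of such points has measure zero.
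\end{proof}

\section{Appendix}

\subsection{Bernstein's stabilization theorem}

Let $L'$ be the group of points of a connected reductive group over $\Q_p$. Let $P' = M'N^{+}$ be a parabolic subgroup, with opposite $M'N^{-}$. Suppose that $K$ is a compact open subgroup with an Iwahori decomposition
$$K = (K \cap N^{+})(K \cap M')(K \cap N^{-}).$$
An element $b$ of the split centre of $M'$ is \emph{strictly positive} for $(P',K)$ if the groups $b^i(K \cap N^{+})b^{-i}$ and $b^{-i}(K \cap N^{-})b^{i}$, for $i \geq 0$, form decreasing sequences with trivial intersection. We put $T = e_K b e_K$, where $e_K$ is the average over $K$.

\begin{theo}[Bernstein \cite{Be}; see {\cite[\S VI.9]{Re}}] \label{bernstein}
There are arbitrarily small compact open subgroups $K$ with an Iwahori decomposition and the following property. For every strictly positive $b$, there is an integer $i_0$ such that $\ker T^{i_0+1} = \ker T^{i_0}$ on $V^K$ for every smooth complex representation $V$ of $L'$.
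\end{theo}

\begin{coro} \label{identity}
For every $m \geq 0$ there is $h \in \Q[L']$ such that $T^{i}\phi = h\,T^{i+m}\phi$ for all $i \geq i_0$ and every $K$-fixed vector $\phi$ in a representation of $L'$ over a field of characteristic zero.
\end{coro}

\begin{proof}
Let $\phi_0 \in \Q[L'/K]$ be the trivial coset. Apply the theorem to the quotient of $\mathbb{C}[L'/K]$ by the subrepresentation generated by $T^{i_0+m}\phi_0$. It shows that $T^{i_0}\phi_0$ is a complex linear combination of translates of $T^{i_0+m}\phi_0$. All these vectors are rational, so the coefficients can be taken in $\Q$. Now apply the equivariant map that sends $\phi_0$ to $T^{i-i_0}\phi$.
\end{proof}

\subsection{Separation of singularities}

Let $\mu \in E[[z]]$ be a power series that is not a constant in $\Z_{\geq 0}$, and put $\mu_0=\mu(0)$. Let $d$ be the order of $\mu-\mu_0$ at $z=0$ if $\mu_0 \in \Z_{\geq 0}$, and let $d=0$ otherwise.

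\begin{lemm} \label{separation}
Let $\varepsilon \in p^{\Z}$, and let $(a_i)$ be a finite family of elements of $E$. For each $i$, let $\varphi_i$ be a polar part whose coefficients are power series over $E$ converging on the closed disc of radius $1/\varepsilon$. Put
$$\Phi_i = (1+a_is)^\mu\, \varphi_i\Big(\frac{s}{1+a_is}\Big) \in \cP(E[[s]]).$$
If $\sum_i \Phi_i=0$, then $z^d \sum_{a_i \in B} \Phi_i=0$ for every closed disc $B \subset E$ of radius $\varepsilon$.
\end{lemm}

\begin{proof}
We use the variable $u=-1/s$, so that
$$\Phi_i = (1-a_i/u)^\mu\, \varphi_i\big(-1/(u-a_i)\big).$$
The coefficients of the second factor are analytic on $\{|u-a_i| \geq \varepsilon\} \cup \{\infty\}$. Let $(B_l)$ be the distinct closed discs of radius $\varepsilon$ that contain some $a_i$, and choose $b_l \in B_l$. Distinct points $b_l$ are at distance greater than $\varepsilon$. Call $\rho \in p^{\Q}$ an \emph{intermediate radius} if it is greater than $\varepsilon$ and smaller than all these distances.

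\medskip
\emph{First case: $\mu_0 \notin \Z$.} Let $\Omega \subset \mathbb{P}^1$ be the connected affinoid defined by $|u-a_i| \geq \varepsilon$ for all $i$, and let $\mathcal{M}$ be the fraction field of $\cO(\Omega)$. Expansion at $\infty$ makes $\mathcal{M}$ a differential subfield of $E(\!(1/u)\!)$. Put $w_i = (1-a_i/u)^{\mu_0}$. We have
$$(1-a_i/u)^\mu = w_i \exp\big((\mu-\mu_0)\log(1-a_i/u)\big).$$
So for $n$ large, the coefficients of $\Phi_i$ lie in
$$\mathcal{L}_i = \sum_{0 \leq j \leq n} \mathcal{M}\, w_i \log^j(1-a_i/u) \subset E(\!(1/u)\!).$$
This is a finite-dimensional differential module over $\mathcal{M}$. Filtering by $j$ shows that its composition factors are all isomorphic to $\mathcal{M}w_i$.

We claim that $\mathcal{M}w_i$ and $\mathcal{M}w_{i'}$ are not isomorphic if $|a_i-a_{i'}|>\varepsilon$. An isomorphism would give $f \in \mathcal{M}^\times$ with
$$\frac{df}{f} = \mu_0\Big(\frac{du}{u-a_i} - \frac{du}{u-a_{i'}}\Big).$$
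The function $f$ has finitely many zeros and poles. So there is an intermediate radius $\rho$ such that $f$ is a unit on the circle $|u-a_i|=\rho$, which lies in $\Omega$. Such a unit has the form $c\,(u-a_i)^n(1+f_1)$ with $\|f_1\|<1$, so the residue of $df/f$ on the circle is the integer $n$. The residue of the right-hand side is $\mu_0$, which proves the claim.

The modules $\sum_{a_i \in B}\mathcal{L}_i$ and $\sum_{a_i \notin B}\mathcal{L}_i$ thus have no common composition factor, and their intersection is zero. The coefficients of $\sum_{a_i \in B}\Phi_i$ belong to both, so they vanish.

\medskip
\emph{Second case: $\mu_0=m \in \Z$.} Let $\cO_l$ be the ring of analytic functions on the open disc $\{|u-b_l|>\varepsilon\} \cup \{\infty\}$. For $a_i \in B_l$, the function $(u-a_i)/(u-b_l)$ is a unit of $\cO_l$, and its logarithm lies in $\cO_l$. Its $\mu$-th power therefore lies in $\cO_l[[z]]$. Hence
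$$\sum_{a_i \in B_l}\Phi_i = (1-b_l/u)^\mu\, G_l, \qquad G_l = \sum_{n \geq 0} c_{l,n}(u-b_l)^{-n} \in \cP(\cO_l),$$
with $c_{l,n} \in \cP(E)$. The operator $\partial = d/du + \mu/u$ satisfies
$$\partial\big((1-b/u)^\mu(u-b)^{-n}\big) = (\mu-n)\,(1-b/u)^\mu (u-b)^{-n-1}.$$
Put $e=\max(m+1,0)$. Apply $u^m\partial^e$ to the relation $\sum_i \Phi_i=0$. We obtain
\begin{equation} \label{ml}
\sum_l (1-b_l/u)^{\mu-m}\,(u-b_l)^{m-e}\,G'_l=0,
\end{equation}
where
$$G'_l = \sum_{n \geq 0} P_n\, c_{l,n}(u-b_l)^{-n} \in \cP(\cO_l), \qquad P_n = \prod_{j=0}^{e-1}(\mu-n-j).$$

Suppose that the $G'_l$ are not all zero, and let $z^{-\nu}$ be the lowest power of $z$ occurring in any of them. We have $(1-b_l/u)^{\mu-m} \equiv 1$ modulo $z$, and $m-e<0$. So the coefficient of $z^{-\nu}$ in \eqref{ml} is a relation $\sum_l f_l=0$, where the $f_l \in \cO_l$ vanish at $\infty$ and are not all zero. Take an intermediate radius $\rho$. The relation holds on the connected affinoid defined by $|u-b_l| \geq \rho$ for all $l$. For each $l$, the function $f_l$ on $\{|u-b_l| \geq \rho\}$ and the function $-\sum_{l' \neq l}f_{l'}$ on $\{|u-b_l| \leq \rho\}$ therefore glue to an analytic function on $\mathbb{P}^1$. This function is constant and vanishes at $\infty$. Hence every $f_l$ is zero, a contradiction.

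It follows that $P_nc_{l,n}=0$ for all $l$ and $n$. If $m<0$, then $P_n=1$. If $m \geq 0$, at most one factor of $P_n$ is not a unit of $E[[z]]$, and such a factor equals $\mu-m$. In both cases $P_n$ divides $z^d$. So $z^dG_l=0$ for all $l$.
\end{proof}

\end{document}
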